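\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{thmA}{Theorem \ref{thm:pentagon}}
\newtheorem*{thmB}{Theorem \ref{thm:count}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fd}{\mathfrak{d}}
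\newcommand{\eps}{\varepsilon}
\newcommand{\sm}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}

\title{Counting periodic paths of a given period on the pentagon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an asymptotic formula, valid for almost every $n$, for the number of periodic billiard trajectories on the regular pentagon that have combinatorial period $2n$ and no rotational symmetry. Davis and Leli\`evre conjectured that this number is asymptotic to $n/4$. The true coefficient depends on the prime factors of $n$, and its mean is $25\sqrt5/(9\pi^2\phi^2)=0.2404\ldots$. We deduce this from a local--global theorem, with multiplicities, for every positive integer linear form on the saddle connection vectors of the golden L. The proof uses the circle method on this thin orbit and needs no expander property.
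\end{abstract}

\section{Main results, introduction and background}

\subsection{Periodic trajectories on the pentagon: from listing to counting}

Veech showed that the number of families of periodic billiard trajectories of length at most $N$ in a regular polygon is asymptotic to a multiple of $N^2$ \cite{V1}. For the pentagon, Davis and Leli\`evre arranged all of these families in a tree, from which one can read off the \emph{combinatorial period}, or number of bounces \cite{DL}. Their computations led them to two conjectures about the \emph{asymmetric} trajectories, meaning those without rotational symmetry. The first says which periods occur. The second says how often: there should be asymptotically $n/4$ asymmetric trajectories of period $2n$ \cite[Conjectures 4.3 and 4.4]{DL}.

This paper is about the second conjecture. Theorems like Veech's control long averages over $n$, and would allow nearly all trajectories to share a sparse set of periods. We determine the count for individual $n$, outside a set of density zero.

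\subsection{Main results}\label{sec:main}

Let $\phi=(1+\sqrt5)/2$, let $e_1,e_2$ be the standard basis of $\R^2$, and put
\[
\sigma_0=\sm1\phi01,\qquad \sigma_1=\sm\phi\phi1\phi,\qquad
\sigma_2=\sm\phi1\phi\phi,\qquad \sigma_3=\sm10\phi1 .
\]
Let $\Lambda$ be the set of images of $e_1$ under products of these matrices. Its elements are the long saddle connection vectors of the golden L in the cone $\Sigma=\{v_1>0,\ v_2\ge0\}$. Each has the form $v=(a+b\phi,\,c+d\phi)$ with integers $a,b,c,d\ge0$, and gives a short and a long trajectory on the double pentagon, with periods
\begin{equation}\label{eq:periods}
2(a+b+c+d)\qquad\text{and}\qquad 2(a+2b+c+2d).
\end{equation}
If $(d-b)+2(c-a)\equiv0\pmod5$, the two corresponding billiard trajectories are asymmetric and have these same periods. Otherwise they have rotational symmetry and, for $v\neq e_1$, periods five times as large \cite{DFT,DL}.

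Let $a(n)$ be the number of asymmetric trajectories of period $2n$, where we count one short and one long trajectory for each $v\in\Lambda$. For a prime $p\ge7$, let $c_p(n)$ be $p-1$ if $p\mid n$ and $-1$ otherwise, and set
\[
E_p(n)=\begin{cases}1+c_p(n)/(p^2-1)^2&\text{if }p\equiv\pm1\pmod5,\\
1-c_p(n)/(p^4-1)&\text{if }p\equiv\pm2\pmod5,\end{cases}
\qquad E(n)=\prod_{p\ge7}E_p(n).
\]
The product $E(n)$ is always within one percent of $1$.

\begin{thmA}
We have $\sum_{n\le N}|a(n)-\kappa(n)E(n)\,n|=o(N^2)$, where
\[
\kappa(n)=\frac{25}{9\pi^2}\Big(\frac{s(n)}{\phi}+\frac{l(n)}{\phi^3}\Big),
\qquad
\begin{array}{c|cccc}
\gcd(n,6)&1&2&3&6\\ \hline
s(n)&9/10&27/20&3/5&9/10\\
l(n)&36/25&9/25&48/25&12/25\\
\kappa(n)\approx&0.2522&0.2587&0.2319&0.1884
\end{array}
\]
In particular, $a(n)\sim\kappa(n)E(n)\,n$ along a set of integers of density one.
\end{thmA}

So the conjectured linear growth holds for almost every $n$, and the coefficient is close to $1/4$ when $3\nmid n$. However, $a(n)/n$ has no limit, so the conjecture is false as stated. Identifying mirror-image branches of the tree would only rescale the count.

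We prove this as a case of a general theorem, which says that a linear form takes almost every value on $\Lambda$ as often as local considerations predict.

\begin{thmB}
Let $h(v)$ be a linear form in $a,b,c,d$ with positive integer coefficients, and let $w(v)\in[0,1]$ depend only on $(a,b,c,d)$ modulo a fixed integer. Put $r(n)=\sum_{v\in\Lambda,\,h(v)=n}w(v)$. Then
\[
\sum_{n\le N}\big|r(n)-C_h\,\fS(n)\,n\big|=o(N^2),
\]
where the constant $C_h$ and the singular series $\fS$ are given in Definition~\ref{def:series}.
\end{thmB}

It also follows that for almost every $n$, asymptotically one sixth of the double pentagon trajectories of period exactly $2n$ give asymmetric billiard paths. Their directions and Euclidean lengths have explicit limiting distributions (Corollary~\ref{cor:directions}). This answers two further questions from \cite{DL}, when trajectories are sorted by combinatorial period. We do not prove the asymptotic formula for every $n$, and we give no rate of convergence.

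\subsection{The analogous count for the square}

On the square table, a primitive vector $(a,b)$ in the first quadrant gives a trajectory of period $2(a+b)$. The number with period $2n$ is therefore $n\prod_{p\mid n}(1-1/p)$. The coefficient again depends on the prime factors of $n$, and its mean is $6/\pi^2$. This count is easy because the primitive vectors are cut out by congruences. The set $\Lambda$ is not: it contains only about $N^2$ of the $N^4$ points $(a,b,c,d)$ of size $N$.

\subsection{Previous work on periods in the pentagon}

The description of the periods in \S\ref{sec:main} is due to Davis, Fuchs and Tabachnikov \cite{DFT} and to Davis and Leli\`evre \cite{DL}. Kontorovich and Zhang \cite{KZ} proved that $a(n)\ge1$ for all but $O(N/(\log N)^{1/40})$ integers $n\le N$, by applying a sieve to a few explicit families of trajectories. They name two obstacles to using the circle method here. The orbit is too thin for existing methods, and they did not have expansion of the congruence quotients for all moduli.

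Theorems~\ref{thm:count} and~\ref{thm:pentagon} and Corollary~\ref{cor:directions} are new, as is the minor arc estimate behind them, Proposition~\ref{prop:minor}. We get past the first obstacle because a typical vector of length $N$ in $\Lambda$ has a Galois conjugate of length about $N^{1/3}$. It therefore lies in a box with only $N^{8/3}$ lattice points. This box resonates at frequencies near irrational elements of $\Q(\sqrt5)$ as well as near rationals, and much of the work is to control these frequencies. We avoid the second obstacle by estimating everything outside a bounded number of major arcs.

\subsection{Related work}

The circle method for thin orbits is due to Bourgain and Kontorovich \cite{BK,BK2}. We borrow from \cite{BK}, and from Frolenkov and Kan \cite{FK}, the idea of building words from blocks of rapidly increasing sizes and cutting them at a place that depends on the frequency. Those papers count a specially constructed part of an orbit, which gives lower bounds for multiplicities, while we count the whole orbit. Discarding atypical words before an $L^2$ estimate is a device also used by Tao \cite{Tao}.

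The exponent $1/3$ is the second Lyapunov exponent of the golden L \cite{Ba,BM}. It is a ratio of areas of triangles \cite{Wr}, which comes from the modular embedding of Cohen and Wolfart \cite{CW}. McMullen \cite{Mc} has used the size of Galois conjugates to study the arithmetic of this and other Veech groups. The congruence quotients were determined in \cite{LL,KZ,Ca}.

\section{Words in the tree and their Galois conjugates}

\subsection{The tree}

Let $\OO=\Z[\phi]$. We write $x'$ for the Galois conjugate of a number, vector or matrix, and embed $\OO^2$ as a lattice in $\R^2\times\R^2$ by $x\mapsto(x,x')$. Let $t(x)=(x-x')/\sqrt5$, so that $t(a+b\phi)=b$. The lattice $\OO^2$ is its own dual under the pairing $t(x\cdot y)$. A form $h=\alpha_1a+\alpha_2b+\alpha_3c+\alpha_4d$ as in Theorem~\ref{thm:count} can be written
\begin{equation}\label{eq:lambda}
h(v)=t(\lambda\cdot v),\qquad \lambda=(\lambda_1,\lambda_2)=(\alpha_2+\alpha_1/\phi,\ \alpha_4+\alpha_3/\phi)\in\OO^2,
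\end{equation}
and $h(v)\asymp|v|$ on $\Lambda$. We fix $h$ and $w$, and let constants depend on them.

The matrices $\sigma_i$ generate a group $\Gamma$, the $(2,5,\infty)$ triangle group. The four sectors $\sigma_i\Sigma$ partition $\Sigma$, so the $\sigma_i$ generate a free monoid $\cM$, whose elements we call \emph{words}. By the Tree Theorem of \cite{DL}, $\Lambda=\Gamma e_1\cap\Sigma$, and each $v\in\Lambda$ equals $ge_1$ for exactly one word $g$ whose rightmost letter is not $\sigma_0$. This word has operator norm $\|g\|\asymp|v|$. A \emph{run} in a word is a factor $\sigma_0^k$ or $\sigma_3^k$.

\begin{lemma}\label{lem:tree}
\begin{enumerate}
\item Distinct $u,v\in\Lambda$ satisfy $|u\wedge v|\ge1$. There are $O(T^2)$ vectors in $\Lambda$, and $O(T^2)$ words, of norm at most $T$.
\item The map $g\mapsto\lambda g$ is injective on $\cM$, and $\|g'\|\le\|g\|$ on $\cM$.
\item If a word $g$ is not a single run and has no run longer than $R\geq1$, then all of its entries are $\gg\|g\|/R^2$.
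\end{enumerate}
\end{lemma}

\begin{proof}
(1) Use $\Gamma$ to move $u$ to $e_1$. The orbit $\Gamma e_1$ consists of the four quarter-turns of $\Lambda$, so its vectors other than $\pm e_1$ have second coordinate at least $1$ in absolute value. Hence the directions of the vectors of length at most $T$ are $T^{-2}$-separated. For words, use the injection $g\mapsto g\sigma_2e_1$.

(2) Transposition permutes the $\sigma_i$, so the sector containing $\lambda g$ determines the last letter of a nonempty word $g$. Also, each letter increases the sum of the coordinates. This gives injectivity. The inequality holds because $|a+b\phi'|\le a+b\phi$ when $a,b\ge0$.

(3) The word begins with $\sigma_1$ or $\sigma_2$, or with a run followed by a different letter. In each case both of its columns have slope between $1/(CR)$ and $CR$. Transposing gives the same bound for the rows.
\end{proof}

\subsection{The size of a typical conjugate}

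\begin{lemma}\label{lem:growth}
The following hold uniformly over unit row vectors $\omega\in\R^2$.
\begin{enumerate}
\item $\sum_{\gamma\in\Gamma,\ \|\gamma\|\le T}|\omega\gamma'|^{-2}\ll T^2$.
\item For each $\eps>0$ there is $\delta>0$ such that $T^{1/3-\eps}\le|\omega\gamma'|\le T^{1/3+\eps}$ for all but $O(T^{2-\delta})$ of the $\gamma\in\Gamma$ with $\|\gamma\|\le T$.
\end{enumerate}
Since $\Gamma$ is closed under transposition, the same statements hold for column vectors.
\end{lemma}

\begin{proof}
Map the hyperbolic triangle with vertices $i,e^{\pi i/5},\infty$ conformally onto the one with vertices $i,e^{2\pi i/5},\infty$, and extend by reflection. This gives the modular embedding \cite{CW}, a holomorphic map $f:\HH\to\HH$ with $f(\tau+\phi)=f(\tau)-\phi'$ and $f(-1/\tau)=-1/f(\tau)$. Define $u$ on $\HH$ by
\[
e^{-u}=\operatorname{Im}f\,/\,|\omega_1f-\omega_2|^2 .
\]
Then $e^{-u}$ is a positive harmonic function, and its value at $\gamma i$ is $|\omega\gamma'|^{-2}$. Let $\rho\le1$ be the squared norm of the derivative of $f$ in the hyperbolic metric. Then $\Delta u=|\nabla u|^2=\rho$. The function $\rho$ is $\Gamma$-invariant, and its mean is the ratio of the areas of the two triangles, $(\pi/10)/(3\pi/10)=1/3$.

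The points $\gamma i$ with $\|\gamma\|\le T$ lie in the disc of radius $2\log T$ about $i$. A sum over these points of a positive function with bounded logarithmic gradient is at most a constant times the integral of that function over a slightly larger disc. So (1) follows from the mean value property.

For (2), solve $\Delta\chi=\rho-1/3$ in $L^2(\Gamma\backslash\HH)$. The gradient of $\chi$ is bounded: at height $y$ in the cusp, the zeroth Fourier mode has first derivative $O(1/y)$, and the remainder has Euclidean gradient $O(1/y^2)$. For small real $s$, the function $V=e^{s(u-\chi)}$ therefore satisfies $\Delta V\le\mu V$, where $\mu=s/3+Cs^2$. Its mean $m(R)$ over the circle of radius $R$ about $i$ satisfies the radial form of this inequality. Thus $m(R)$ is at most $m(0)$ times the spherical function with eigenvalue $\mu$, which is $O(e^{\mu R})$. Summing over the orbit as before,
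\[
\sum_{\|\gamma\|\le T}|\omega\gamma'|^{2s}\ll T^{2+2s/3+2Cs^2}.
\]
Markov's inequality, with small $s$ of each sign, gives (2).
\end{proof}

\subsection{Good words}

Fix a small absolute constant $\eps>0$. Let $W_0$ be large, and let $N$ be large in terms of $W_0$. Put $W_i=W_0^{(1+\eps)^i}$ and $V_i=W_0W_1\cdots W_{i-1}$, so that
\begin{equation}\label{eq:blocks}
W_i=W_0V_i^{\eps}.
\end{equation}
Let $I$ and $J$ be the largest indices with $V_I\le N^{1/4}$ and $V_J\le N^{3/4-2\eps}$.

Take the word $g$ of a vector $v\in\Lambda$ with $N/2\le h(v)\le4N$. For $i=0,\dots,I-1$ in turn, remove from its left end the shortest word $b_i$ of norm at least $W_i$. Remove $c_0,\dots,c_{J-1}$ from its right end in the same way. These \emph{blocks} have norms at most $3W_i\le W_i^{1+\eps}$, whose product is $o(N)$. So they do not overlap, and
\[
g=b_0b_1\cdots b_{I-1}\;m\;c_{J-1}\cdots c_1c_0
\]
for some word $m$.

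\begin{definition}\label{def:good}
The vector $v$ and its word are \emph{good} if, for all applicable $i$:
\begin{enumerate}
\item $b_i$ and $c_i$ have no run longer than $W_i^\eps$;
\item $\|b_i'\|$ and $\|c_i'\|$ are at most $W_i^{1/3+\eps}$;
\item $|c_0'e_1|\ge W_0^{1/3-\eps}$ and $\|c_{i+1}'c_i'\|\ge(W_iW_{i+1})^{1/3-\eps}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:good}
There is $\delta>0$ such that all but $O(W_0^{-\delta}N^2)$ of these vectors are good. Here $\delta$ and the implied constant do not depend on $W_0$.
\end{lemma}

\begin{proof}
We count the vectors $v=p\,b\,r\,e_1$ in which the factor $b$ is $b_i$, $c_i$, $c_{i+1}c_i$, or a maximal run meeting $b_i$ or $c_i$. Then $\|p\|$ or $|re_1|$ is at most $V_{i+2}^2$. By Lemma~\ref{lem:tree} and a dyadic decomposition, there are $O(L^2\log W_i)$ such pairs $(p,r)$ with $\|p\|\,|re_1|\le L$.

If $b=\sigma_0^k$ is a maximal run, then the first coordinate of $(1,1)p$ is $\gg\|p\|$, and the second coordinate of $re_1$ is $\gg|re_1|$. So $|v|\gg k\|p\|\,|re_1|$, and likewise for $\sigma_3^k$. Summing over $k$, runs longer than $W_i^{\delta_1}$ account for $O(N^2W_i^{-\delta_1}\log W_i)$ vectors. We take $\delta_1=\min(\eps,\delta_0/8)$, where $\delta_0$ is the exponent that Lemma~\ref{lem:growth}(2) gives for $\eps/2$.

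Discard these vectors for every $i$, and suppose that $b$ violates condition (2) or (3). Let $T=W_i$ if $b$ is one block, and $T=W_iW_{i+1}$ if it is two. There are $O(T^{2-\delta_0})$ possibilities for $b$, and its entries are $\gg T^{1-2\delta_1}$. This accounts for $O(N^2T^{-\delta_0/2}\log W_i)$ vectors. Now sum over $i$.
\end{proof}

By Lemma~\ref{lem:tree}(3), all entries of the blocks $b_i$ and $c_i$ of a good word are $W_i^{1+O(\eps)}$. It follows that $\|m\|\le N^{O(\eps)}$. The conjugates of the right-hand blocks also multiply without much cancellation:

\begin{lemma}\label{lem:avalanche}
In a good word, $|c_{j-1}'\cdots c_0'e_1|=V_j^{1/3+O(\eps)}$ for each $j\le J$.
\end{lemma}

\begin{proof}
The upper bound is immediate. For the lower bound, let $z_i=c_{i-1}'\cdots c_0'e_1$. We show by induction that $|z_{i+1}|\ge W_i^{1/3-5\eps}|z_i|$, which holds for $i=0$. Choose a unit vector $u$ on which $c_{i+1}'c_i'$ attains its norm. By conditions (2) and (3), $|c_i'u|\ge W_i^{1/3-4\eps}$, and $c_{i+1}'$ stretches $c_i'u$ by at least $W_{i+1}^{1/3-3\eps}$. Since $\det c_i'=1$, the lines through $c_i'u$ and $z_{i+1}$ make an angle $O(W_i^{-2/3+9\eps})$. So $c_{i+1}'$ stretches $z_{i+1}$ by at least $W_{i+1}^{1/3-3\eps}-1$.
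\end{proof}

\subsection{Cutting a good word in two}

Fix a smooth function $\psi:\R\to[0,1]$ that is supported in $[1/2,4]$ and equals $1$ on $[1,2]$. Put
\[
F(n)=\psi(n/N)\sum_{v\text{ good},\ h(v)=n}w(v).
\]
Each estimate below takes place at a \emph{scale} $U$, with $1\le U\ll N$. We write $A\lesssim B$ for $A\le C_1U^{C_2\eps}B$, where $C_2$ is absolute and $C_1$ may depend on $\eps$ and $W_0$. We write $A\approx B$ if $A\lesssim B\lesssim A$. It matters that the loss is a power of $U$ and not of $N$.

\begin{lemma}\label{lem:cut}
Let $1\le X\ll\min(U^3,N^{3/4})$ and $Y=N/X$. Then $F$ is a sum of $\lesssim1$ functions of the form
\[
n\longmapsto\psi(n/N)\sum_{x\in\cX,\ y\in\cY,\ t(x\cdot y)=n}\beta(y),
\]
where $|\beta|\le1$, and the sets $\cX\subset\OO^2$ and $\cY\subset\Lambda$ have the following properties.
\begin{enumerate}
\item[(a)] $\#\cX\lesssim X^2$, and each $x\in\cX$ has $|x|\lesssim X$ and $|x'|\lesssim X^{1/3}$.
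\item[(b)] $\#\cY\lesssim Y^2$, and each $y\in\cY$ has $|y|\approx Y$ and $|y'|\le N^{O(\eps)}Y^{1/3}$. If $X\ge N^{1/3}$, then $|y'|\approx Y^{1/3}$.
\item[(c)] Let $\fd\subset\OO$ be an ideal of norm $D\ll U^2$, let $1\le G\ll U$, and suppose that $G^{1/2}D^{3/4}\lesssim Y$. The number of $y\in\cY$ that lie in a given class modulo $\fd$, and make an angle $\lesssim1/G$ with a given line, is $\lesssim Y^2/(GD^{3/2})$.
\item[(d)] If $X\ge N^{1/3}$ and $G^{3/2}D^{3/4}\lesssim Y$, then the bound in {\rm(c)} also holds when the angle condition is imposed on $y'$ instead of $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:blocks}, any size $V\ll U^{O(1)}$, measured from either end of the word, is reached at a block boundary up to a factor $\approx1$. The factor $m$ lies between this boundary and the end only if $V\ge N^{1/5}$, and in that case $N^{O(\eps)}\approx1$.

Cut each good word as $g_Lg_R$ at a boundary where the left part has size $\approx X$, and put $x=\lambda g_L$ and $y=g_Re_1$. Then $h(v)=t(x\cdot y)$. At least one side of the cut is a block with comparable entries, so $|x|\approx X$ and $|y|\approx Y$. Split the words into $\lesssim1$ classes according to $g_L$ modulo the period of $w$ and, if the cut lies between $c_{i+1}$ and $c_i$, according to $c_{i+1}$. Within a class, the conditions of Definition~\ref{def:good} restrict $g_L$ and $g_R$ separately, and $w(v)$ depends only on $y$. Let $\cX$ and $\cY$ come from all of the allowed left and right parts of the stated sizes. Lemmas~\ref{lem:tree} and~\ref{lem:avalanche} give (a) and (b).

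For (c), cut again to write $y=g\,m_1u$, where $g$ is a word of size $\approx G^{1/2}$ and $u=c_{j-1}\cdots c_0e_1$ has size $\approx D^{3/4}$. There are $\lesssim Y^2/(GD^{3/2})$ choices for $m_1$. The sector $g\Sigma$ has angle $\lesssim1/G$ and contains both $y$ and $g\sigma_2e_1$. So Lemma~\ref{lem:tree}(1) leaves $\lesssim1$ choices for $g$. Now $u$ is determined modulo $\fd$, and it satisfies $|u|\lesssim D^{3/4}$ and $|u'|\lesssim D^{1/4}$. Nonzero elements of $\fd$ have norm at least $D$ in absolute value, so there are $\lesssim1$ choices for $u$.

For (d), take $g$ of size $\approx G^{3/2}$ instead. Then there are $\lesssim Y^2/(G^3D^{3/2})$ choices for $m_1$, so we must show that there are $\lesssim G^2$ choices for $g$. Write $y=gy_0$, and let $\omega_0$ be a unit normal to $y'$. Since $\det g'=1$, Lemma~\ref{lem:avalanche} gives $|\omega_0g'|=|y_0'|/|y'|\approx G^{-1/2}$. Also $\|g'\|\lesssim G^{1/2}$. So a unit normal $\omega$ to the given line satisfies $|\omega g'|\lesssim G^{-1/2}$. By Lemma~\ref{lem:growth}(1), this holds for $\lesssim G^3/G$ words $g$.
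\end{proof}

\section{The number of vectors with a given value}

\subsection{The main term}

\begin{definition}\label{def:series}
With $\lambda$ as in \eqref{eq:lambda}, let $C_h=50\phi/(3\pi^2\lambda_1\lambda_2)$. For a multiple $q$ of the period of $w$, let $\Omega_q$ be the image of $\Gamma e_1$ in $(\OO/q\OO)^2$, and put
\[
\fS_q(n)=\frac{q}{\#\Omega_q}\sum_{v\in\Omega_q,\ h(v)\equiv n\bmod q}w(v),
\qquad \fS(n)=\lim_{Q\to\infty}\fS_{Q!}(n).
\]
\end{definition}

\begin{theorem}[Counting Theorem]\label{thm:count}
The function $r(n)=\sum_{v\in\Lambda,\,h(v)=n}w(v)$ satisfies
\[
\sum_{n\le N}\big|r(n)-C_h\,\fS(n)\,n\big|=o(N^2).
\]
\end{theorem}

We prove this in \S\ref{sec:proof}. First we check that the main term makes sense, and that it is correct on average.

\begin{lemma}\label{lem:local}
The set $\Omega_q$ consists of all the vectors that reduce into $\Omega_p$ for each prime $p\mid q$. For $p\ge5$, the set $\Omega_p$ consists of all unimodular vectors. The limit defining $\fS(n)$ is uniform in $n$. If $p\ge7$ does not divide the period of $w$, and $\lambda$ is unimodular modulo $p$, then $p$ contributes the factor $E_p(n)$ to $\fS(n)$.
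\end{lemma}

\begin{proof}
The reduction of $\Gamma$ modulo $q$ is the product of its reductions modulo the prime powers in $q$, and for $p\ge5$ these are the full special linear groups \cite[\S3]{KZ}. Next, $\Gamma$ contains the map $z\mapsto z+p^k\phi\,(z\wedge v)\,v$ for each $v\in\Gamma e_1$. For $v=e_2,\sigma_1e_1,\sigma_2e_1,\sigma_3e_1$, these maps move $e_1$ by $p^k$ times
\[
(0,\phi),\qquad(\phi^2,\phi),\qquad(\phi^3,\phi^3),\qquad(\phi^2,\phi^3).
\]
These four vectors span $\OO^2$ over $\Z$. So for $k\ge1$ the set $\Omega_{p^{k+1}}$ is the full preimage of $\Omega_{p^k}$.

It follows that $\fS_q$ stops changing once the exponent of a given prime in $q$ is large. For $p$ as in the last sentence of the lemma, exponent $1$ suffices. For $p\nmid j$, the mean of $e^{2\pi ijh(v)/p}$ over the unimodular vectors is $-1/(p^4-1)$ if $p$ is inert, and $1/(p^2-1)^2$ if $p$ splits. This gives the factor $E_p(n)=1+O(p^{-3})$.
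\end{proof}

\begin{lemma}\label{lem:average}
For a fixed multiple $q$ of the period of $w$,
\[
\sum_{n\le T,\ n\equiv n_0\bmod q}r(n)=\frac{C_h\fS_q(n_0)}{2q}\,T^2+o(T^2).
\]
\end{lemma}

\begin{proof}
We use Veech's theorem \cite{V1,V2}: for a discrete orbit in $\R^2\setminus\{0\}$ of a lattice in $SL_2(\R)$, the measures $T^{-2}\sum_v\delta_{v/T}$ converge to a multiple of Lebesgue measure. For $\Gamma e_1$, the cusp has width $\phi$ and $\Gamma\backslash\HH$ has area $3\pi/5$, so the multiple is $2\phi/(\pi\cdot3\pi/5)=10\phi/(3\pi^2)$. The theorem applies also to the principal congruence subgroup of level $q$. Since $\Gamma$ permutes the classes in $\Omega_q$ transitively, they all have the same density.

By Lemma~\ref{lem:growth}(2), we have $h(v)=\lambda\cdot v/\sqrt5+O(T^{1/2})$ for all but $o(T^2)$ of the vectors of length $O(T)$. The triangle $\{v\in\Sigma:\lambda\cdot v\le\sqrt5\,T\}$ has area $5T^2/(2\lambda_1\lambda_2)$, and the formula follows.
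\end{proof}

\subsection{From exponential sums to coincidences}

Write $e(x)=e^{2\pi ix}$ and $\widehat F(\theta)=\sum_nF(n)e(n\theta)$. Let $\mathfrak m_Q$ be the set of $\theta\in[0,1]$ that are not within $Q/N$ of a rational number with denominator at most $Q$. The following estimate is the heart of the paper.

\begin{proposition}\label{prop:minor}
There is an absolute constant $\delta_*>0$ such that, for $1\le Q\le N^{1/10}$,
\[
\int_{\mathfrak m_Q}|\widehat F(\theta)|^2\,d\theta\le C(W_0)\,Q^{-\delta_*}N^3 .
\]
\end{proposition}

We will split $\mathfrak m_Q$ into pieces $Z$, and choose a scale $U$ and a cut $X$ for each piece. Let $Z^+$ be the $(U^\eps/N)$-neighborhood of $Z$.

\begin{definition}
A \emph{coincidence} for $\theta\in Z^+$ is a triple $(y,\tilde y,z)\in\cY\times\cY\times\OO^2$ such that, for some $\tilde\theta\in Z^+$,
\begin{equation}\label{eq:coin}
|\theta y-\tilde\theta\tilde y-z|\le X^{-1}\qquad\text{and}\qquad
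|\theta y'-\tilde\theta\tilde y'-z'|\le X^{-1/3}.
\end{equation}
Let $M$ be the largest number of coincidences, over all $\theta\in Z^+$ and all of the sets $\cY$ in Lemma~\ref{lem:cut}. Put $\mathcal E=X^{2/3}M/Y^4$.
\end{definition}

\begin{lemma}\label{lem:dispersion}
If $Z\subset[0,1]$ has measure $O(U^2/N)$, then $\int_Z|\widehat F|^2\lesssim(\mathcal E+U^{-1})N^3$.
\end{lemma}

\begin{proof}
Each term in Lemma~\ref{lem:cut} contributes $\int\widehat\psi(\tau)S(\theta+\tau/N)\,d\tau$ to $\widehat F(\theta)$, where
\[
S(\theta)=\sum_{x\in\cX}\sum_{y\in\cY}\beta(y)\,e\big(\theta\,t(x\cdot y)\big).
\]
The range $|\tau|>U^\eps$ contributes $\lesssim U^{-10}N^2$. So by Minkowski's inequality it is enough to bound $\mathcal I=\int_{Z^+}|S|^2$.

Choose a nonnegative Schwartz function $\Phi$ on $\R^2\times\R^2$ that is at least $1$ on $\cX$ and has integral $\lesssim X^{8/3}$, and whose Fourier transform for the pairing $t$ is supported in $\{|z|\le X^{-1},\ |z'|\le X^{-1/3}\}$. By Cauchy--Schwarz,
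\[
\mathcal I^2\le\#\cX\sum_{x\in\OO^2}\Phi(x)\,\Big|\int_{Z^+}\overline{S(\theta)}\sum_{y\in\cY}\beta(y)\,e\big(\theta\,t(x\cdot y)\big)\,d\theta\Big|^2 .
\]
Expanding the square and applying Poisson summation in $x$ gives
\[
\mathcal I^2\lesssim X^{14/3}\iint_{Z^+\times Z^+}|S(\theta)S(\tilde\theta)|\;
\#\{(y,\tilde y,z)\text{ satisfying \eqref{eq:coin}}\}\,d\tilde\theta\,d\theta .
\]
By symmetry we may replace $|S(\theta)S(\tilde\theta)|$ by $|S(\theta)|^2$. For fixed $\theta$ and a fixed triple, \eqref{eq:coin} confines $\tilde\theta$ to an interval of length $\lesssim1/N$. Hence $\mathcal I\lesssim X^{14/3}M/N=\mathcal EN^3$.
\end{proof}

To count coincidences, we approximate $\theta$ by elements of $\Q(\sqrt5)$ in both real embeddings at once.

\begin{definition}
The \emph{denominator} of $\xi\in\Q(\sqrt5)$ is the ideal $\{d\in\OO:d\xi\in\OO\}$. Let $D$ be its norm, and for real $\theta$ put
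\[
A=1+N|\theta-\xi|,\qquad B=1+N^{1/3}|\theta-\xi'| .
\]
Let $\varkappa=1/1000$. We say that $\theta\in[0,1]$ has
\begin{itemize}
\item \emph{rational type} if $q^3AB^2\le N^{5/6+\varkappa}$ for some rational $\xi$ with denominator $q$;
\item \emph{quadratic type} if $DAB\le N^{1/2+\varkappa}$ for some irrational $\xi$;
\item \emph{generic type} if it has neither of these types.
\end{itemize}
\end{definition}

For rational $\xi$ we have $D=q^2$ and $B\le A$, so $q^3AB^2\le(DAB)^{3/2}$. Thus if $\theta$ has generic type, then $DAB>N^{1/2+\varkappa}$ for every $\xi$.

\begin{lemma}\label{lem:fractions}
Let $\fd\subset\OO$ be an ideal of norm $D$, and consider the $\xi\in\fd^{-1}$ with $|\xi|\ll1$. The values of $\xi-\xi'$ are spaced at least $1/D$ apart, and each is taken $O(\sqrt D)$ times. The number of irrational $\xi$ with $|\xi-\xi'|\le L$ is $O(DL)$.
\end{lemma}

\begin{proof}
Write $\fd^{-1}\cap\Q=q_0^{-1}\Z$. Then $q_0$ divides $\fd$, so $q_0^2\le D$. Since $\OO$ has index $D$ in $\fd^{-1}$, we have $t(\fd^{-1})=(q_0/D)\Z$, and each of these values is taken $O(q_0)$ times.
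\end{proof}

\subsection{Frequencies of generic type}

\begin{lemma}\label{lem:generic}
There is an absolute constant $\eta>0$ with the following property. If $Z$ is the set of frequencies of generic type, $U=N$ and $X=N^{3/4-\eta}$, then $\mathcal E\lesssim N^{-2\eta}$.
\end{lemma}

\begin{proof}
We show that $M\lesssim Y^2=N^{1/2+2\eta}$, which suffices.

Suppose first that $y=\tilde y$. By \eqref{eq:coin}, the element $z\wedge y$ of $\OO$ has norm $\lesssim(Y/X)^{4/3}$, so it vanishes. As $y$ is unimodular, $z=ky$ with $k\in\OO$. By \eqref{eq:coin} both $k$ and $k'$ are bounded. So there are $\lesssim Y^2$ such coincidences.

Otherwise $d=y\wedge\tilde y\ne0$, and we can write $z=\xi y-\tilde\xi\tilde y$ with $\xi,\tilde\xi\in\Q(\sqrt5)$. Since $y$ and $\tilde y$ are unimodular, $\xi$ and $\tilde\xi$ have the same denominator, and it divides $d$. Now \eqref{eq:coin} reads
\begin{equation}\label{eq:offsets}
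|(\theta-\xi)y-(\tilde\theta-\tilde\xi)\tilde y|\le X^{-1},\qquad
|(\theta-\xi')y'-(\tilde\theta-\tilde\xi')\tilde y'|\le X^{-1/3}.
\end{equation}
So $(\theta,\xi)$ and $(\tilde\theta,\tilde\xi)$ have the same parameters $D,A,B$, up to factors $\approx1$. Taking the wedge product with $\tilde y$ gives $A|d|\lesssim Y^2$ and $B|d'|\lesssim Y^{2/3}$. Therefore
\[
DAB\lesssim Y^{8/3}=N^{2/3+O(\eta)}.
\]

\emph{Choices for $\xi$.} Fix the dyadic sizes of $D$, $A$ and $B$. The point $(\xi,\xi')$ lies in a rectangle of area $O(ABN^{-4/3})$, and the difference of two candidates has norm $\gg D^{-2}$. So there are $O(1+D^2ABN^{-4/3})$ candidates, which is $\lesssim N^{O(\eta)}$ in total.

\emph{Choices for $\tilde\xi$.} We have $|\tilde\xi-\tilde\xi'|\lesssim A/N+BN^{-1/3}\lesssim BN^{-1/3+O(\eta)}$. By Lemma~\ref{lem:fractions}, there are $\lesssim DBN^{-1/3+O(\eta)}$ irrational choices. If $\tilde\xi$ is rational with denominator $q$, then there are $O(q)$ choices. In that case $D=q^2$, and $q^3AB^2\gtrsim N^{5/6+\varkappa}$ because $\tilde\theta\in Z^+$.

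\emph{Choices for $y$ and $\tilde y$.} Fix $\tilde\theta$ to within $1/N$, in one of $\lesssim A$ ways. For $j=1,2$, the pair of coordinates $(y_j,\tilde y_j)$ lies in the $\OO$-module
\[
\{(u,\tilde u)\in\OO^2:\xi u-\tilde\xi\tilde u\in\OO\},
\]
which has index $D$ in $\OO^2$. By \eqref{eq:offsets}, both pairs also lie in a symmetric convex body in $\R^4$ of volume $\lesssim(Y^2/A)(Y^{2/3}/B)$. As $d\ne0$, the two pairs and their multiples by $\phi$ are four linearly independent lattice points in the double of this body. A symmetric convex body with this property contains $O(\text{volume}/\text{covolume})$ lattice points. So there are $\lesssim(Y^{8/3}/DAB)^2$ choices for $(y,\tilde y)$.

Multiplying, the number of coincidences with $y\ne\tilde y$ is
\[
\lesssim N^{O(\eta)}\Big(\max\frac{N}{DAB}+\max\frac{N^{4/3}}{q^3AB^2}\Big)\lesssim N^{1/2-\varkappa+O(\eta)} .
\]
This is at most $Y^2$ if $\eta$ is small enough.
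\end{proof}

\subsection{Frequencies of rational and quadratic type}

For each $\theta\in\mathfrak m_Q$ of rational or quadratic type, choose one $\xi=\xi(\theta)$ that shows this. Sort these $\theta$ into pieces according to whether $\xi$ is rational, and according to the dyadic sizes of $D$, $A$ and $B$. Let $Z$ be one piece. The fractions that occur in it have $\lesssim\nu$ different denominators, with $\lesssim k$ fractions for each denominator, where $\nu$, $k$ and the scale $U$ are as follows:
\[
\begin{array}{llll}
\text{rational type, }D=q^2:&\nu=q,&k=q,&U=qA;\\[2pt]
\text{quadratic type}:&\nu=D,&k=DBN^{-1/3},&U=N.
\end{array}
\]
In the second line we used Lemma~\ref{lem:fractions} and the bound $0<|\xi-\xi'|\ll BN^{-1/3}$. These also show that
\begin{equation}\label{eq:DB}
DB\gg N^{1/3}\qquad\text{for quadratic type.}
\end{equation}
In both cases $Z$ has measure $O(U^2/N)$. We give each point of $Z^+$ the fraction of a nearby point of $Z$, which changes $A$ and $B$ by factors $\approx1$.

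\begin{lemma}\label{lem:resonant}
Suppose that $G\le A$ and Lemma~\ref{lem:cut}{\rm(c)} applies to $G$ and $D$, or that $G\le B$ and Lemma~\ref{lem:cut}{\rm(d)} applies. Then
\begin{equation}\label{eq:main}
\mathcal E\lesssim\frac kG\Big(\frac{X^{2/3}}{D^{3/2}}+\frac{\nu DA^2B^2}{X^2}\Big).
\end{equation}
Suppose instead that $Z$ has quadratic type, $D\le N^{1/3}$, $D^2AB\le X^{4/3}N^{-1/100}$, and $G\le B$. If Lemma~\ref{lem:cut}{\rm(d)} applies to $G$ and the unit ideal, then
\begin{equation}\label{eq:corner}
\mathcal E\lesssim X^{2/3}D^{1/2}/G .
\end{equation}
\end{lemma}

\begin{proof}
Given a coincidence, let $\xi=\xi(\theta)$ and $\tilde\xi=\xi(\tilde\theta)$, with denominators $\fd$ and $\tilde\fd$, and put $\zeta=\xi y-\tilde\xi\tilde y-z$. Then \eqref{eq:coin} says that
\begin{equation}\label{eq:zeta}
(\tilde\theta-\tilde\xi)\tilde y=(\theta-\xi)y+\zeta+O(X^{-1}),\qquad
(\tilde\theta-\tilde\xi')\tilde y'=(\theta-\xi')y'+\zeta'+O(X^{-1/3}).
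\end{equation}
Hence $|\zeta|\lesssim AX^{-1}$ and $|\zeta'|\lesssim BX^{-1/3}$. The factor $N^{O(\eps)}$ in Lemma~\ref{lem:cut}(b) does no harm here: if $U<N^{1/9}$, then $\xi$ is rational and $|\theta-\xi'|\lesssim N^{-8/9}$. Moreover, once $y$ and $\zeta$ are known, \eqref{eq:zeta} determines the line through $\tilde y$ to within an angle $\lesssim1/A$, and the line through $\tilde y'$ to within an angle $\lesssim1/B$.

If $\zeta=0$, then $\tilde\fd=\fd$. There are $\lesssim k$ choices for $\tilde\xi$ and $\lesssim Y^2$ choices for $y$. These determine $\tilde y$ modulo $\fd$, so by Lemma~\ref{lem:cut} there are $\lesssim Y^2/(GD^{3/2})$ choices for $\tilde y$. This gives the first term in \eqref{eq:main}.

If $\zeta\ne0$, choose $\tilde\xi$ in one of $\lesssim\nu k$ ways, and let $D_0$ be the norm of $\fd_0=\fd+\tilde\fd$. The coordinates of $\zeta$ lie in a fractional ideal of norm $\asymp D_0/D^2$. So there are $\lesssim(D^2AB/D_0X^{4/3})^2$ nonzero choices for $\zeta$. Each determines $y$ modulo $\fd/\fd_0$, which leaves $\lesssim Y^2(D_0/D)^{3/2}$ choices for $y$. Then $\tilde y$ is determined modulo $\tilde\fd$, and has $\lesssim Y^2/(GD^{3/2})$ choices as before. The product is largest when $D_0=1$, and it gives the second term.

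Under the hypotheses of \eqref{eq:corner} there is no nonzero $\zeta$, so $\tilde\fd=\fd$. We now make the choices in a different order. There are $\lesssim Y^2$ choices for $y$, and then $\lesssim Y^2/G$ choices for $\tilde y$. By \eqref{eq:zeta}, these determine $\tilde\xi-\tilde\xi'$ to within $\lesssim N^{-1/3}\le1/D$. Lemma~\ref{lem:fractions} leaves $\lesssim D^{1/2}$ choices for $\tilde\xi$.
\end{proof}

It remains to choose where to cut.

\begin{proof}[Proof of Proposition~\ref{prop:minor}]
\emph{Rational type.} Here $B\ll1+AN^{-2/3}\ll A^{1/3}$. Take $G=A$ and $X=q^2A^{1/2}B\,U^{1/200}$. Then $X\ll\min(U^3,N^{3/4})$, and Lemma~\ref{lem:cut}(c) applies because
\[
XG^{1/2}D^{3/4}=q^{7/2}AB\,U^{1/200}\le(q^3AB^2)^{7/6+1/200}\ll N^{0.98}.
\]
By \eqref{eq:main},
\[
\mathcal E\lesssim\frac{X^{2/3}}{q^2A}+\frac{q^4AB^2}{X^2}
=\Big(\frac{B^2U^{1/100}}{q^2A^2}\Big)^{1/3}+U^{-1/100}\ll U^{-1/100}.
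\]

\emph{Quadratic type.} Write $D=N^{\mathsf d}$, $A=N^{\mathsf a}$, $B=N^{\mathsf b}$, $G=N^{\mathsf g}$ and $X^{2/3}=N^{\mathsf x}$. Up to errors $o(1)$, we have $\mathsf d+\mathsf a+\mathsf b\le0.501$ by definition, and $\mathsf d+\mathsf b\ge1/3$ by \eqref{eq:DB}. Lemma~\ref{lem:cut}(d) applies if $2/9\le\mathsf x\le1/2$ and $\mathsf x+\mathsf g+\mathsf d/2\le2/3$. For the unit ideal, the term $\mathsf d/2$ is omitted.

If $\mathsf b\le0.42$, take
\[
\mathsf g=\min\big(\mathsf b,\ \tfrac25-\tfrac34\mathsf d\big),\qquad \mathsf x=\tfrac25-\tfrac13\mathsf g,
\]
which satisfy these conditions. The second term of \eqref{eq:main} is $N$ to the power
\[
3\mathsf d+2\mathsf a+3\mathsf b-\tfrac13-3\mathsf x-\mathsf g\le1.503-\tfrac13-\tfrac65<-0.03 .
\]
The first term is $N$ to the power
\[
\mathsf x+\mathsf b-\tfrac12\mathsf d-\tfrac13-\mathsf g=\tfrac1{15}+\mathsf b-\tfrac12\mathsf d-\tfrac43\mathsf g .
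\]
If $\mathsf g=\mathsf b$, this is at most $\frac1{15}-\frac19$. Otherwise it equals $\mathsf b+\frac12\mathsf d-\frac7{15}\le\frac12(0.42+0.501)-\frac7{15}<-0.006$.

If $\mathsf b>0.42$, then $\mathsf d\le0.081$. Take $\mathsf x=0.3$ and $\mathsf g=0.35$. Since $2\mathsf d+\mathsf a+\mathsf b\le0.582<2\mathsf x-0.01$, we may use \eqref{eq:corner}. It gives $\mathcal E\lesssim N^{0.3+0.0405-0.35}\le N^{-0.009}$.

Together with Lemma~\ref{lem:generic}, this shows that on every piece $\mathcal E\lesssim U^{-3\delta_*}$, for an absolute constant $0<\delta_*<1/3$. We take $\eps$ so small that Lemma~\ref{lem:dispersion} gives $\int_Z|\widehat F|^2\le C(W_0)U^{-2\delta_*}N^3$. Every piece of $\mathfrak m_Q$ has $U\gg Q$, and there are $O(\log^3(2U))$ pieces for each dyadic size of $U$. Summing over the pieces completes the proof.
\end{proof}

\subsection{Proof of the Counting Theorem}\label{sec:proof}

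\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $F_{\rm all}(n)=\psi(n/N)r(n)$ and $F_{\rm main}(n)=\psi(n/N)C_h\fS(n)n$. By a dyadic decomposition, it is enough to show that $\|F_{\rm all}-F_{\rm main}\|_1=o(N^2)$.

Take a large integer $Q$, put $P=Q!$, and let $0<\iota<1/P$. Let $\Pi$ be the operator that averages a function on $\Z$ over the shifts $n\mapsto n+Pj$ with $1\le j\le\iota N$. It does not increase $\ell^1$ norms. Its Fourier multiplier is bounded by $1$, and equals $1+O(PQ\iota)$ outside $\mathfrak m_Q$. The complement of $\mathfrak m_Q$ has measure $O(Q^3/N)$, and $|\widehat F|\ll N^2$. By Parseval's identity and Proposition~\ref{prop:minor},
\[
\|F-\Pi F\|_2^2\ll\big(C(W_0)Q^{-\delta_*}+P^2Q^5\iota^2\big)N^3 .
\]
This function is supported on $O(N)$ integers, so Cauchy--Schwarz bounds its $\ell^1$ norm. Lemma~\ref{lem:good} gives $\|F_{\rm all}-F\|_1\ll W_0^{-\delta}N^2$, and the same bound holds after applying $\Pi$. Finally, Lemma~\ref{lem:average} gives
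\[
\Pi F_{\rm all}(n)=\psi(n/N)C_h\fS_P(n)\,n+O(P\iota N)+o(N),
\]
uniformly in $n$. Altogether,
\[
\limsup_{N\to\infty}\frac{\|F_{\rm all}-F_{\rm main}\|_1}{N^2}
\ll W_0^{-\delta}+\big(C(W_0)Q^{-\delta_*}\big)^{1/2}+PQ^3\iota+\sup_n|\fS_P(n)-\fS(n)| .
\]
Let $\iota\to0$, then $Q\to\infty$, and then $W_0\to\infty$.
\end{proof}

\section{Applications and future directions}

\subsection{Trajectories of a given period}

\begin{theorem}\label{thm:pentagon}
With the notation of \S\ref{sec:main}, we have $\sum_{n\le N}|a(n)-\kappa(n)E(n)\,n|=o(N^2)$. The number of rotationally symmetric trajectories of period $10n$ satisfies the same estimate, with $5\kappa(n)$ in place of $\kappa(n)$.
\end{theorem}

\begin{proof}
By \eqref{eq:periods}, the half-periods of the short and long trajectories are the forms with $\lambda=(\phi,\phi)$ and $\lambda=(\phi^2,\phi^2)$. Their constants $C_h$ are $50/(3\pi^2\phi)$ and $50/(3\pi^2\phi^3)$. We apply the Counting Theorem to each, with $w$ the indicator of the asymmetric directions or of their complement. By Lemma~\ref{lem:local}, it remains to find the local factors at $2$, $3$ and $5$, and we may work modulo these primes.

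The set $\Omega_2$ consists of $(1,0)$, $(\phi,1)$, $(\phi,\phi)$, $(1,\phi)$ and $(0,1)$. The short form is odd on two of these vectors, and the long form is odd on four.

Modulo $3$, the group $\Gamma$ becomes a copy of $SL_2(\mathbf F_5)$ inside $SL_2(\mathbf F_9)$ \cite{LL}. The stabilizers of $e_1$ and of its line have orders $3$ and $12$. So $\Omega_3$ has $40$ vectors, four on each line, and is invariant under multiplication by $\phi^2$, where $\phi$ generates $\mathbf F_9^\times$. Four of these vectors have first coordinate $0$. The $\sigma_3$-orbits of $(1,0)$, $(\phi,1)$ and $(\phi,\phi)$ are distinct and have three elements each. Hence each even power of $\phi$ occurs $3$ times as a first coordinate and each odd power occurs $6$ times, which accounts for the other $36$ vectors. The two forms are $t(u_1)$ and $t(\phi u_1)$, where $u=\sigma_1v$ also runs over $\Omega_3$, and
\[
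t(\phi^j)\equiv0,1,1,2,0,2,2,1\pmod3\qquad\text{for }j=0,\dots,7.
\]
So the short form takes the values $0,1,2$ on $10,15,15$ vectors, and the long form takes them on $16,12,12$ vectors. The local factors are therefore
\[
\begin{array}{c|cc|cc}
&2\nmid n&2\mid n&3\nmid n&3\mid n\\ \hline
\text{short}&4/5&6/5&9/8&3/4\\
\text{long}&8/5&2/5&9/10&6/5
\end{array}
\]
and their products are $s(n)$ and $l(n)$.

Modulo $\sqrt5$ we have $\phi\equiv3$, and the condition for asymmetry becomes $v_1\equiv v_2$. It holds for $4$ of the $24$ nonzero vectors. Adding $\sqrt5\,e_1$ to $v$ changes the two forms by $1$ and $3$, so they are equidistributed modulo $5$ within each class modulo $\sqrt5$. The local factor at $5$ is thus $1/6$ for asymmetric directions, and $5/6$ for the others.
\end{proof}

\begin{example}
For short trajectories of both symmetry types together, the main term is $\frac{50}{3\pi^2\phi}s(n)E(n)n$. Its oscillation is already visible at the top of the tree:
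\[
\begin{array}{c|cccccc}
n&1&2&3&4&5&6\\ \hline
\#\{v\in\Lambda:a+b+c+d=n\}&1&3&2&6&4&8\\
\text{main term}&0.9&2.8&1.9&5.6&4.7&5.6
\end{array}
\]
\end{example}

\subsection{Symmetries, directions and lengths}

\begin{corollary}\label{cor:directions}
Choose a double pentagon trajectory of period $2n$ uniformly at random, and let $v\in\Lambda$ be its vector. As $n\to\infty$ along a set of density one:
\begin{enumerate}
\item the billiard trajectory is asymmetric with probability tending to $1/6$;
\item $\tau=v_2/(v_1+v_2)$ becomes uniform on $[0,1]$, independently of the symmetry type;
\item for pentagons with diagonals of length $1$, the Euclidean length of the double pentagon trajectory, divided by $n$, converges in distribution to
$\frac{\sqrt5}{\phi}\sqrt{1-\tau(1-\tau)/\phi^2}$, with $\tau$ uniform on $[0,1]$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from Theorem~\ref{thm:pentagon}. For (2), let $g$ be a word. The vectors of $\Lambda$ in the sector $g\Sigma$ form the set $g\Lambda$, so we count them by applying the Counting Theorem to $h\circ g$ and $w\circ g$. This does not change $\fS$. It divides $C_h$ by the product of the column sums of $g$, and the reciprocal of this product is the length of the interval of $\tau$ in $g\Sigma$. These countably many intervals form arbitrarily fine partitions of $[0,1)$, so a diagonal argument gives (2).

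For (3), the linear map from the golden L to the double pentagon takes $e_1$ and $e_2$ to unit vectors at an angle of $\pi/5$ \cite{DL}. It therefore takes $v$ to a vector of length $(v_1+v_2)\sqrt{1-\tau(1-\tau)/\phi^2}$. This is the length of the short trajectory, and the long one is $\phi$ times as long. By Lemma~\ref{lem:growth}(2), for almost every $n$, all but $o(n)$ of the vectors with $h(v)=n$ have $v_1+v_2\sim\sqrt5\,n/\lambda_1$. Now apply (2).
\end{proof}

\subsection{A conjecture and a question}

Theorem~\ref{thm:pentagon} suggests the following corrected form of the growth conjecture.

\begin{conjecture}
We have $a(n)\sim\kappa(n)E(n)\,n$ as $n\to\infty$, with no exceptional set.
\end{conjecture}

A mean square estimate cannot prove this. For some other thin orbits, reciprocity laws create an infinite exceptional set \cite{RS,KZ}.

\begin{question}
For which other lattice polygons does the Counting Theorem hold? The octagon has the same exponent $1/3$ as the pentagon \cite{Ba}. The heptagon has a cubic trace field, so there are two conjugates to control, and the estimates of \S3 do not apply to it.
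\end{question}

\end{document}
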